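\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\X}{\mathbf X}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\operatorname{val}}

\begin{document}

\thispagestyle{empty}

\centerline{\Large\bf Locally elliptic actions on weakly systolic complexes}

\vspace{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{footnotesize}\noindent{\bf Abstract.}
We prove that a finitely generated group acting on a weakly systolic complex either has bounded orbits or contains an element of positive translation length. Nothing is assumed about dimension or local finiteness. This establishes the conjecture of Haettel and Osajda for systolic and weakly systolic complexes. If the complex has no infinite cliques, a group with bounded orbits stabilizes a simplex. Thus the fixed point theorem of Chepoi and Osajda extends from finite groups to all finitely generated groups whose elements have fixed points. In particular, torsion subgroups of weakly systolic groups are finite.\\
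The proofs use only the metric of the $1$--skeleton. They also give the Berger--Wang identity for finite sets of automorphisms of weakly bridged graphs.
\end{footnotesize}

\bigskip

\section{Introduction}\label{intro}

Systolic complexes, introduced by Chepoi \cite{Ch00}, Januszkiewicz--\'Swi\c atkowski \cite{JS} and Haglund \cite{Ha}, are simplicial counterparts of CAT(0) spaces. Their $1$--skeleta are the bridged graphs of metric graph theory. Osajda \cite{Os} defined the larger class of \emph{weakly systolic} complexes, which also contains the thickenings of CAT($-1$) cubical complexes. Following a partial result of Przytycki \cite{Pr}, Chepoi and Osajda \cite[Theorem C]{CO} proved that a finite group acting on a locally finite weakly systolic complex stabilizes a simplex.

For an infinite group there is an obvious obstruction to such a conclusion. An automorphism $g$ is \emph{hyperbolic} if its \emph{translation length}
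$$\tau(g)=\lim_{n\to\infty} \frac{d(x,g^nx)}{n}$$
is positive, where $d$ is the metric of the $1$--skeleton. A group containing such an element has unbounded orbits. An action is \emph{elliptic} if its orbits are bounded, and \emph{locally elliptic} if every cyclic subgroup acts elliptically. Haettel and Osajda \cite[Section 2.1]{HO} conjectured that locally elliptic actions of finitely generated groups on nonpositively curved complexes are elliptic. Items (7) and (9) of their list of complexes are the systolic complexes, with no bound on the dimension, and the finite dimensional weakly systolic complexes.

Several cases are known. The theorem of Norin--Osajda--Przytycki \cite{NOP} on $2$--dimensional CAT(0) complexes applies to systolic complexes of dimension two. Haettel and Osajda \cite{HO} treated graphs of finite combinatorial dimension, and strongly rigid actions on $18$--systolic complexes. Single automorphisms were studied by Elsner \cite{El} in the systolic case and by Laz\u ar \cite{La} in the weakly systolic case. For recent results on torsion groups acting on small cancellation complexes and on CAT(0) spaces see Duda--Gui \cite{DG} and Hou--Izeki--Ji--Karlsson--Wu \cite{HIJKW}.

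In this paper we prove the conjecture for all weakly systolic complexes. Unless the contrary is stated, our complexes may be infinite dimensional, and their $1$--skeleta may contain infinite cliques. The proof has two halves, which are linked by the \emph{asymptotic joint displacement} of a finite set $S$ of automorphisms,
$$\ell(S)=\lim_{n\to\infty}\frac1n\max_{g\in S^n}d(x,gx).$$
The first half is carried out in Section \ref{sec:bw}:

\medskip\noindent
{\bf Theorem A.} {\it For every nonempty finite set $S$ of automorphisms of a weakly systolic complex,
$$\ell(S)=\sup_{n\ge1}\ \max_{g\in S^n}\frac{\tau(g)}n.$$}

This is a geometric form of the Berger--Wang identity for matrices \cite{BW}. It was established for Gromov hyperbolic spaces by Oreg\'on-Reyes \cite{OR} and Breuillard--Fujiwara \cite{BF}. It holds for symmetric spaces of non-compact type, but fails for Euclidean spaces \cite{BF}. The second half occupies Sections \ref{sec:height} and \ref{sec:zero}:

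\medskip\noindent
{\bf Theorem B.} {\it Let a group $G$, generated by a finite symmetric set $S$, act on a weakly systolic complex. If $\ell(S)=0$, then the orbits of $G$ are bounded.}

\medskip
Together these two statements give our main result.

\medskip\noindent
{\bf Theorem C.} {\it A finitely generated group acting on a weakly systolic complex either has bounded orbits or contains a hyperbolic element. In particular, if the action is locally elliptic, then it is elliptic.}

\medskip
In Section \ref{sec:fix} we pass from bounded orbits to fixed points. Here infinite cliques must be excluded, as they are by convention in \cite{Os}. Locally finite complexes and finite dimensional complexes have none.

\medskip\noindent
{\bf Theorem D.} {\it Let a finitely generated group $G$ act on a weakly systolic complex without infinite cliques. The following conditions are equivalent:
\begin{itemize}
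\item[(a)] $G$ stabilizes a simplex;
\item[(b)] every element of $G$ stabilizes a simplex;
\item[(c)] no element of $G$ is hyperbolic.
\end{itemize}
In particular, every finitely generated torsion group acting on such a complex fixes a point.}

\medskip
This extends \cite[Theorem C]{CO}, whose case of a finite complex is used at the last step of our proof. Recall that a group is \emph{weakly systolic} if it acts geometrically on a weakly systolic complex.

\medskip\noindent
{\bf Corollary.} {\it Every torsion subgroup of a weakly systolic group is finite.}

\medskip
Let us indicate what replaces finiteness of the dimension. For Theorem A we measure the width of intervals. Geodesics which overlap along a wide interval can be concatenated exactly, while paths which are narrow at all scales satisfy a local-to-global principle. For Theorem B we show that a counterexample would preserve a Busemann-type function on an ultrapower of the complex. The absence of induced $4$--cycles forces many sets of neighbors to be nested, and this either produces a hyperbolic element or bounds an orbit. In Section \ref{sec:final} we discuss the hypotheses of Theorems C and D.

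\section{Preliminaries}

\subsection{Weakly bridged graphs}
Graphs are connected and simple. We write $u\sim v$ if $u$ and $v$ are adjacent, and $u\simeq v$ if they are adjacent or equal. The set of neighbors of $v$ is $N(v)$, and $B_r(C)$ is the set of vertices within distance $r$ of a vertex or a set $C$. The \emph{interval} $I(u,v)$ is the union of the vertex sets of all geodesics from $u$ to $v$, and $D_u(v)=N(v)\cap I(u,v)$. A set is \emph{convex} if it contains the interval between any two of its vertices. The neighbors in a convex set $C$ of a vertex $v\notin C$ form a clique; we use this constantly. Two sets are \emph{nested} if one contains the other. The Gromov product
$$(p|q)_y=\tfrac12\big(d(p,y)+d(y,q)-d(p,q)\big)$$
is $1$--Lipschitz in each variable.

A graph is \emph{weakly bridged} if all sets $D_u(v)$ are cliques and the following \emph{triangle condition} holds: if $v\sim w$ and $d(u,v)=d(u,w)=k\ge1$, then $v$ and $w$ have a common neighbor at distance $k-1$ from $u$. Equivalently, it is a weakly modular graph without induced $4$--cycles; balls around vertices in such a graph are convex \cite[Theorem 3.1]{CO}. A \emph{weakly systolic complex} is the complex whose simplices are the finite cliques of a weakly bridged graph. From now on $\X$ denotes such a complex, and we identify it with its graph. All actions are by automorphisms.

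We need two standard properties of weakly modular graphs; see \cite{Ch89,CCHO}.

\medskip\noindent
{\it Local convexity.} A set which induces a connected subgraph, and which contains all common neighbors of any two of its vertices at distance $2$, is convex.

\medskip\noindent
{\it Quasi-medians.} For any vertices $v_1,v_2,v_3$ there are vertices $v_1',v_2',v_3'$ and an integer $k\ge 0$, called the \emph{size}, with the following properties whenever $\{i,j,l\}=\{1,2,3\}$. The vertices $v_i,v_i',v_j',v_j$ lie in this order on a geodesic, and every vertex of $I(v_j',v_l')$ is at distance $k$ from $v_i'$.

\medskip
The \emph{slices} of $I(p,q)$ are the convex sets $B_k(p)\cap B_{d(p,q)-k}(q)$. The \emph{width} $\omega(p,q)$ is the largest diameter of a slice.

Let $f$ be the distance to a fixed vertex. A \emph{lower neighbor} of $v$ is a neighbor at which $f$ equals $f(v)-1$. Suppose $f$ is constant on a path $v_0,\dots,v_n$. A \emph{descent array} over this path is obtained by setting $v_i^0=v_i$ and choosing a common lower neighbor $v_i^{j+1}$ of $v_i^j$ and $v_{i+1}^j$, for $0\le i<n-j$. The $j$th \emph{row} is $v^j_0,\dots,v^j_{n-j}$. Consecutive vertices of a row are equal or adjacent, being lower neighbors of one vertex. So the construction can be continued as long as $f$ is positive. The same definition will be used for the height functions of Section \ref{sec:height}.

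\begin{lemma}[Three vertices]\label{three}
Let $y,p,q$ be vertices of $\X$ and let $r\ge 0$ be an integer.
\begin{itemize}
\item[(a)] There is $q'\in I(y,q)\cap I(p,q)$ with $d(y,q')\le 2(p|q)_y$. If $2(p|q)_y=1$, we may require that $d(p,q')=d(p,y)$.
\item[(b)] If $r\le d(y,q)-d(p,q)$, then $I(y,p)\cap I(y,q)$ contains a vertex at distance $r$ from $y$.
\item[(c)] If $y\ne p,q$, then $y\notin I(p,q)$ if and only if $a\simeq b$ for some $a\in D_p(y)$ and $b\in D_q(y)$.
\item[(d)] If $r\le (p|q)_y$, then there are $a\in I(y,p)$ and $b\in I(y,q)$, both at distance $r$ from $y$, with $d(a,b)\le r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $y',p',q'$ be a quasi-median of size $k$, and let $t=d(y,y')$. Then $(p|q)_y=t+k/2$, $d(y,q')=t+k$, $d(p,q')=d(p,y)-t$ and $d(y,q)-d(p,q)\le t$. This gives (a) and (b).

In (c) the ``if'' part is clear. Suppose $y\notin I(p,q)$. If $t>0$, then $D_p(y)$ meets $D_q(y)$. Otherwise $k>0$, and we apply the triangle condition to $q'$ and the first edge of a geodesic from $y$ to $p'$.

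In (d) we take $a=b\in I(y,y')$ if $r\le t$. Otherwise let $j=r-t\le k$, and let $b\in I(y',q')$ be at distance $j$ from $y'$. A geodesic from $y'$ to $b$ stays at distance $k$ from $p'$. The vertex $a=v^j_0$ of a descent array over it, for $f=d(p',\cdot)$, has the required properties.
\end{proof}

\subsection{Convex sets}

\begin{lemma}[Projections]\label{proj}
Let $C$ be a nonempty convex set in $\X$.
\begin{itemize}
\item[(a)] For every vertex $v$ and every $c\in C$, the interval $I(v,c)$ contains a vertex of $C$ nearest to $v$. Any two vertices of $C$ nearest to $v$ are at distance at most $d(v,C)$.
\item[(b)] Let $\sigma$ be a clique disjoint from $C$. The sets $N(y)\cap\sigma$, $y\in C$, are pairwise nested or disjoint. For $v\in\sigma$, the sets $N(v)\cap N(w)\cap C$, $w\in\sigma$, are pairwise nested.
\item[(c)] If moreover $\sigma$ is finite and each of its vertices has a neighbor in $C$, then $\sigma$ has a common neighbor in $C$.
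\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $c_0\in C$ be nearest to $v$, and let $v',c_0',c'$ be a quasi-median of $v,c_0,c$, of size $k$. Convexity gives $c_0',c'\in C$. Thus $c_0'=c_0$ and $d(v,c')=d(v,c_0)$. If $c$ is also nearest to $v$, then $c'=c$ and $d(c_0,c)=k\le d(v,C)$.

(b) If either assertion fails, there are $v,w,w'\in\sigma$ and $y,y'\in N(v)\cap C$ with $y\sim w$, $y'\sim w'$, $y\not\sim w'$ and $y'\not\sim w$. Then $y\sim y'$, and $y,w,w',y'$ is an induced $4$--cycle.

(c) By (b), it suffices to treat an edge $vw$. Let $c\in C$ be adjacent to $w$. If $c\not\sim v$, then by (a) some $c'\in C$ lies in $D_c(v)$. Since $w\in D_c(v)$, we have $c'\sim w$.
\end{proof}

The set $B_1(C)$ need not be convex, even if $C$ is an edge. The next lemma shows that only the radius $1$ is exceptional; compare the study of convexity of balls in \cite{Os}.

\begin{lemma}[Balls around convex sets]\label{balls}
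If $C$ is convex and $r\ge2$, then $B_r(C)$ is convex.
\end{lemma}

\begin{proof}
By local convexity it suffices to show the following: if $d(y,C)=n\ge3$ and $a,b$ are neighbors of $y$ in $B_{n-1}(C)$, then $a\simeq b$. Choose $k,k'\in C$ with $d(a,k)=d(b,k')=n-1$. Both are nearest to $y$, so a quasi-median of $y,k,k'$ has the form $y',k,k'$. If $y'=y$, then $d(a,k')=n$. If $y'\neq y$, then $a$ is equal or adjacent to a vertex of $D_k(y)\cap D_{k'}(y)$. In both cases $d(a,k')\le n$. If $d(a,k')=n-1$, then $a,b\in D_{k'}(y)$ and we are done.

So let $d(a,k')=n$. By Lemma \ref{proj}(a) we may choose $k$ adjacent to $k'$. The triangle condition, applied to $y$ and $kk'$, shows that there is $c\in D_k(y)\cap D_{k'}(y)$. Then $a\simeq c\simeq b$. Let $b_1$ be a common neighbor of $b$ and $c$ at distance $n-2\ge1$ from $k'$, and let $b_2\in D_{b_1}(k')$. We have $d(a,b_2)\le 2+(n-3)=n-1$. Thus $k$ and $b_2$ are neighbors of $k'$ in $B_{n-1}(a)$, so $k\simeq b_2$. Hence $d(b,k)\le n-1$, and $a,b\in D_k(y)$.
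\end{proof}

\subsection{Ultrapowers}
Fix a vertex $x$ and an ultrafilter $\U$ on an index set. The \emph{ultrapower} $\X^*$ is the graph whose vertices are the families $y=(y_m)$ of vertices of $\X$ with $\lim_\U d(x,y_m)<\infty$. Two families are identified, or joined by an edge, if their terms are equal, or adjacent, for $\U$--almost all $m$. Then $d(y,z)=\lim_\U d(y_m,z_m)$, and the two defining conditions show that $\X^*$ is weakly bridged. Constant families embed $\X$ isometrically into $\X^*$, and every action on $\X$ extends to $\X^*$. The numbers $\tau(g)$ and $\ell(S)$, and the boundedness of orbits, do not depend on the base vertex. So they are unchanged by this extension.

\section{The Berger--Wang identity}\label{sec:bw}

We first prove two lemmas on wide intervals and one on narrow intervals.

\begin{lemma}[Concatenation]\label{concat}
If $p\in I(u,q)$, $q\in I(p,w)$ and $\omega(p,q)\ge2$, then $u,p,q,w$ lie in this order on a geodesic.
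\end{lemma}

\begin{proof}
Let $k$ be least such that the slice of $I(p,q)$ at distance $k$ from $p$ contains distinct nonadjacent vertices $a,b$. Then $k\ge2$. Choose $a_1\in D_p(a)$ and $b_1\in D_p(b)$. By the choice of $k$ we have $a_1\simeq b_1$, so they have a common neighbor $v$ at distance $k-2$ from $p$.

We claim that $D_w(v)=D_q(v)$. Since $q\in I(v,w)$, we have $a_1,b_1\in D_q(v)\subseteq D_w(v)$. Let $c\in D_w(v)$. By Lemma \ref{proj}(c), the clique $\{a_1,b_1,c\}$ has a common neighbor $z$ closer to $w$. Since $z,a\in D_w(a_1)$ and $z,b\in D_w(b_1)$, we get $z\in I(a,b)$. Thus $z$ lies in the slice of $a$ and $b$, and $c\in D_q(v)$. This proves the claim.

As $v\in I(u,q)$, the claim and Lemma \ref{three}(c) give $v\in I(u,w)$. Finally $p\in I(u,v)$ and $q\in I(v,w)$.
\end{proof}

\begin{lemma}[Wide intervals]\label{wide}
Let $s=(u|q)_p+(p|w)_q$ and suppose that $4s+2\le\omega(p,q)$. Then there are vertices $p',q'$ with $d(p,p')+d(q,q')\le2s$ such that $u,p',q',w$ lie in this order on a geodesic. Moreover,
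$$d(u,w)=d(u,q)+d(p,w)-d(p,q).$$
\end{lemma}

\begin{proof}
We first check that
\begin{equation}\label{loss}
\omega(p,q')\ge\omega(p,q)-2d(q,q')\quad\text{for all }q'\in I(p,q).
\end{equation}
By induction we may assume that $q'\in D_p(q)$. Let $a\in I(p,q)\setminus\{q\}$. Since $D_p(q)$ is a clique, $d(a,q')\le d(a,q)$, and so $2(p|q')_a\le1$. By Lemma \ref{three}(a), $a$ is equal or adjacent to a vertex of $I(p,q')$ at the same distance from $p$. This gives \eqref{loss}.

By Lemma \ref{three}(a), choose $q'\in I(p,q)\cap I(p,w)$ with $d(q,q')\le2(p|w)_q$. Then choose $p'\in I(p,q')\cap I(u,q')$ with $d(p,p')\le2(u|q')_p\le2(u|q)_p$. Two applications of \eqref{loss} give $\omega(p',q')\ge2$. Lemma \ref{concat} now shows that
$$d(a,b)=d(a,p')+d(p',q')+d(q',b)\quad\text{for }a\in\{u,p\},\ b\in\{q,w\}.$$
Both assertions follow.
\end{proof}

\begin{lemma}[Narrow intervals]\label{narrow}
Let $t=\omega(p,q)+2(p|q)_y$. If $d(u,y)-d(u,p)>t$, then $(u|q)_y\le t+1$.
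\end{lemma}

\begin{proof}
By Lemma \ref{three}(a) we can move $y$ into $I(p,q)$ by a distance at most $2(p|q)_y$. So it suffices to treat the case $y\in I(p,q)$. Put $r=\omega(p,q)+1\le d(u,y)-d(u,p)$ and suppose that $(u|q)_y\ge r$. Lemma \ref{three}(b),(d) gives vertices $c\in I(y,p)\cap I(y,u)$, $a\in I(y,u)$ and $b\in I(y,q)$, all at distance $r$ from $y$, with $d(a,b)\le r$. The vertices $a$ and $c$ are nearest to $y$ in the ball $B_{d(u,y)-r}(u)$, so $d(a,c)\le r$ by Lemma \ref{proj}(a). Hence $d(p,a)\le d(p,y)$ and $d(a,q)\le d(y,q)$. Thus $a$ and $y$ lie in one slice of $I(p,q)$, although $d(a,y)>\omega(p,q)$. This is a contradiction.
\end{proof}

We can now prove Theorem A. The selection of good indices in Case 2 below is the usual rising sun argument, as in Pliss's lemma \cite{Pl}.

\begin{theorem}[Berger--Wang identity]\label{bw}
For every nonempty finite set $S$ of automorphisms of $\X$ we have $\ell(S)=\sup_{n\ge1}\max_{g\in S^n}\tau(g)/n$.
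\end{theorem}

\begin{proof}
Write $\ell=\ell(S)$. The right-hand side is clearly at most $\ell$, so we may assume $\ell>0$. By subadditivity, $\max_{g\in S^n}d(x,gx)\ge\ell n$ for all $n$. Put
$$\delta(p,q)=\tfrac1{32}\max\{\omega(p,q)-2,\,0\}.$$
For a word $W=s_1\cdots s_n$ in $S$, let $x_i=s_1\cdots s_ix$. A \emph{subdivision} of $W$ is a sequence $0=i_0<\dots<i_k=n$, and its \emph{pieces} are the pairs $(x_{i_{t-1}},x_{i_t})$. Let $a(W)$ be the minimum, over all subdivisions, of the sum of $d(p,q)-\delta(p,q)$ over the pieces $(p,q)$.

\medskip\noindent
{\it Case 1: there are $L\ge 1$ and $\kappa>0$ with $a(W)\le(\ell-\kappa)L$ for all words $W$ of length $L$.}

Let $K$ exceed the number of words of length at most $L$. Let $n$ be a large multiple of $L$, and choose a word of length $2Kn$ with $d(x_0,x_{2Kn})\ge2Kn\ell$. As $n\to\infty$, the definition of $\ell$ gives the uniform bound $d(x_i,x_j)\le\ell(j-i)+o(n)$ for $i\le j$. By the triangle inequality,
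\begin{equation}\label{linear}
d(x_i,x_j)=\ell(j-i)+o(n)\qquad(0\le i\le j\le 2Kn).
\end{equation}
Cut the word into blocks of length $L$, and subdivide each block optimally. Set $w=x_{2Kn}$ and $q'_0=x_0$. For $k=1,\dots,K$ we construct a piece $(p_k,q_k)$ between the positions $(2k-1)n$ and $2kn$, and vertices $p_k',q_k'$, such that
$$d(p_k,p_k')+d(q_k,q_k')\le2\delta(p_k,q_k),\qquad \omega(p_k,q_k)>2,$$
and $q_{k-1}',p_k',q_k',w$ lie in this order on a geodesic.

Let $u=q_{k-1}'$. It is within a distance independent of $n$ from some $x_i$ with $i\le(2k-2)n$. Sum over the pieces $(p,q)$ between $(2k-1)n$ and $2kn$. The distances to $u$ and to $w$ telescope, so \eqref{linear} gives
$$\sum\big((u|q)_p+(p|w)_q\big)=\sum d(p,q)-\ell n+o(n)\le\sum\delta(p,q)-\kappa n+o(n).$$
For large $n$, some piece therefore satisfies $(u|q)_p+(p|w)_q<\delta(p,q)$. Lemma \ref{wide} applies to this piece and completes the inductive step.

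The vertices $p_1',q_1',\dots,p_K',q_K'$ lie in this order on one geodesic. Two of the chosen pieces correspond to the same word. They have the form $(p,q)$ and $(gp,gq)$, where $g$ is conjugate to an element of $S^m$ and $m\ge n$ is the difference of their positions. With $\delta=\delta(p,q)$, the Lipschitz property of Gromov products shows that
$$(p|gq)_q,\quad (p|gp)_q,\quad (p|gq)_{gp}\quad\text{are at most }4\delta,$$
while $\omega(p,q)=32\delta+2$.

Put $A_t=d(p,g^tq)$ and $E_t=d(p,g^tp)$. Suppose that $A_t-E_t=A_1-E_1$ for some $t\ge1$. Then $(p|g^tq)_{g^tp}=(p|gq)_{gp}\le4\delta$. So Lemma \ref{wide} applies to the pair $(g^tp,g^tq)$, with $u=p$ and with $w$ equal to $g^{t+1}q$ or $g^{t+1}p$. It gives
$$A_{t+1}=A_t+A_1-A_0,\qquad E_{t+1}=A_t+E_1-A_0.$$
In particular $A_{t+1}-E_{t+1}=A_1-E_1$. By induction these formulas hold for all $t\ge1$. Hence $\tau(g)=A_1-A_0=\ell m+o(n)$ by \eqref{linear}. Since $m\ge n$, the theorem follows in this case.

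\medskip\noindent
{\it Case 2: for every $n$ there is a word $W$ of length $n$ with $a(W)\ge\ell n$.}

Fix $0<\eps<10^{-4}$. Choose $L$ such that $R=\max_{g\in S^L}d(x,gx)$ satisfies $1/\eps\le R\le\ell L/(1-\eps)$. Let $M$ be large, and let $W$ be a word of length $ML$ with $a(W)\ge\ell ML$. Write $y_k=x_{kL}$, and let $\varphi(k)$ be the value of $a$ on the first $kL$ letters of $W$. Then
$$\varphi(j)-\varphi(i)\le d(y_i,y_j)-\delta(y_i,y_j),\qquad d(y_i,y_j)\le R(j-i)\qquad(i<j).$$
Thus the numbers $e_t=R-\varphi(t)+\varphi(t-1)$ are nonnegative, and their sum is at most $\eps RM$.

Call $k\in\{0,\dots,M\}$ \emph{good} if $\sum_{i<t\le j}e_t\le4\eps R(j-i)$ whenever $i=k$ or $j=k$. Working from left to right, we cover the indices which fail with $i=k$ by disjoint intervals $[i,j)$ violating this inequality. So there are at most $M/4$ of them. Likewise at most $M/4$ indices fail with $j=k$. For large $M$ we can therefore find good indices $k<k'<M$, with $n=k'-k\ge3$, at which the same block of length $L$ begins. Then there is $g$, conjugate to an element of $S^{nL}$, with $gy_k=y_{k'}$ and $gy_{k+1}=y_{k'+1}$.

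If $i<j$ are both within distance $r$ of the same good index, then $\sum_{i<t\le j}e_t\le8\eps Rr$. Consequently
\begin{equation}\label{thin}
d(y_i,y_j)\ge R(j-i)-8\eps Rr,\qquad\omega(y_i,y_j)\le258\eps Rr.
\end{equation}
Say that a vertex $u$ \emph{sees} $[i,j]$ if $d(u,y_j)-d(u,y_i)\ge(1-6000\eps)R(j-i)$.

\medskip\noindent
{\bf Claim:} {\it Let $i<m<j$ be within distance $r\le10\min\{m-i,j-m\}$ of a good index. If $u$ sees $[i,m]$, then $u$ sees $[m,j]$.}

\medskip\noindent
{\bf Proof of Claim:} By \eqref{thin} we have $(y_i|y_j)_{y_m}\le4\eps Rr$, and therefore
$$\omega(y_i,y_j)+2(y_i|y_j)_{y_m}\le266\eps Rr<(1-6000\eps)R(m-i).$$
Lemma \ref{narrow} gives $(u|y_j)_{y_m}\le267\eps Rr$. Hence
$$d(u,y_j)-d(u,y_m)=d(y_m,y_j)-2(u|y_j)_{y_m}\ge R(j-m)-542\eps Rr,$$
which proves the claim.

\medskip
Choose $b\ge0$ with $3\cdot2^b\le n<6\cdot2^b$. The claim applies to any three consecutive terms of the sequence
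$$k,\ k+1,\ k+2,\ k+4,\ \dots,\ k+2^b,\ k'-2^b,\ \dots,\ k'-2,\ k'-1,\ k',\ k'+1.$$
So if $u$ sees $[k,k+1]$, then $d(u,gy_k)-d(u,y_k)\ge(1-6000\eps)Rn$ and $u$ sees $[k',k'+1]$. The latter means that $g^{-1}u$ sees $[k,k+1]$. By \eqref{thin}, $y_k$ sees $[k,k+1]$. Applying the above to $u=y_k,g^{-1}y_k,g^{-2}y_k,\dots$, we obtain
$$\tau(g)\ge(1-6000\eps)Rn\ge(1-6000\eps)\,\ell\, nL.$$
Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Height functions}\label{sec:height}

In this section we show that a counterexample to Theorem B would preserve a Busemann-type function.

A \emph{height function} on a weakly bridged graph is an integer-valued $1$--Lipschitz function $h$ whose sublevel sets are convex and for which every vertex has a lower neighbor. Its \emph{levels} are the sets $\{h=t\}$. For a clique $\sigma$ in one level, let $\pi(\sigma)$ be the set of common lower neighbors of the vertices of $\sigma$; we write $\pi(v)$ for $\pi(\{v\})$. The set $\pi(\sigma)$ is a clique, and it is nonempty if $\sigma$ is finite, by Lemma \ref{proj}(c). In particular, descent arrays exist over every path in a level. By Lemma \ref{proj}(a),
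\begin{equation}\label{descend}
h(z)<h(v)\quad\Longrightarrow\quad I(v,z)\cap\pi(v)\ne\emptyset.
\end{equation}

We call $h$ \emph{saturated} if the following holds for every nonempty countable clique $\sigma$ in one level. The set $\pi(\sigma)$ is nonempty, and it contains a neighbor of every vertex $z$ which lies two levels below $\sigma$ and is at distance $2$ from all vertices of $\sigma$.

\begin{lemma}[Limits of distance functions]\label{limit}
Let $C_m$ be nonempty convex sets in $\X$ with $d(x,C_m)\to\infty$, and let $\U$ be a nonprincipal ultrafilter on $\mathbb N$. Then
$$h(y)=\lim_\U\big(d(y_m,C_m)-d(x,C_m)\big)$$
is a saturated height function on $\X^*$.
\end{lemma}

\begin{proof}
The sublevel sets are convex by Lemma \ref{balls}, and the other conditions on a height function are clear. For finite $\sigma$, saturation follows from Lemma \ref{proj}(c), applied to the sublevel set below $\sigma$ and to its intersection with $B_1(z)$. For infinite $\sigma$, let $y^n$ be a solution for the first $n$ vertices. Choose decreasing sets $J_n\in\U$, with $J_n\subseteq[n,\infty)$, on which the terms $y^n_m$ satisfy the corresponding finitely many conditions. Setting $y_m=y^n_m$ for $m\in J_n\setminus J_{n+1}$ gives a solution for $\sigma$.
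\end{proof}

A pair $(p,q)$ is \emph{straight} for $h$ if $h$ is constant on $I(p,q)$.

\begin{lemma}[Straight pairs]\label{straight}
Let $h$ be a height function and let $n=d(p,q)$.
\begin{itemize}
\item[(a)] If $y\in I(p,q)$ and $h(p),h(q)\le h(y)$, then $(p,y)$ or $(y,q)$ is straight.
\item[(b)] If $(p,q)$ is straight, then all rows of a descent array over a geodesic from $p$ to $q$ are geodesics, and $\omega(p,q)\le5$.
\item[(c)] Let $h(p)=h(q)$. If $(p,q)$ is not straight, then the interior of some geodesic from $p$ to $q$ lies below the level of $p$. In any case, $d(p',q')\le n+1$ for all $p'\in\pi(p)$ and $q'\in\pi(q)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By convexity $h\le h(y)$ on $I(p,y)\cup I(y,q)$. If both intervals contained vertices below $y$, then $y$ would lie between two such vertices, which is impossible.

(b) If the $j$th row is not a geodesic, then $z=v^j_0$ satisfies $2(p|q)_z\le j-1$. By Lemma \ref{three}(a), $z$ is within distance $j-1$ of $I(p,q)$. This contradicts $h(z)=h(p)-j$.

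For the bound on the width let $n\ge1$, $u=v^1_0$ and $w=v^1_{n-1}$. Since $u,w\notin I(p,q)$, we have $d(u,q)=d(p,w)=n$ and $(u|q)_p=(p|w)_q=1/2$. If $\omega(p,q)\ge6$, then Lemma \ref{wide} gives $d(u,w)=n$. But $d(u,w)\le n-1$.

(c) Let $z\in I(p,q)$ lie below $p$. By \eqref{descend}, some geodesic through $z$ has its second and its penultimate vertex below $p$. By convexity the same holds for its whole interior. So in this case $p$ and $q$ have lower neighbors at distance $n-2$. If $(p,q)$ is straight and $n\ge1$, they have lower neighbors at distance $n-1$, by (b). The last assertion follows, since $\pi(p)$ and $\pi(q)$ are cliques.
\end{proof}

\begin{proposition}[Shrinking horoballs]\label{shrink}
Let $\mathcal H$ be a family of height functions on $\X$ such that $\{h\le-24\}\cap\{h'\le0\}\ne\emptyset$ for all $h,h'\in\mathcal H$. If the set $K=\bigcap_{h\in\mathcal H}\{h\le0\}$ is unbounded, then $\bigcap_{h\in\mathcal H}\{h\le-1\}\neq\emptyset$.
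\end{proposition}

\begin{proof}
The convex set $K$ contains a geodesic of length $144$. We may assume that some $h\in\mathcal H$ vanishes at its midpoint. By Lemma \ref{straight}(a), one half $v_0,\dots,v_{72}$ joins a pair which is straight for $h$. Let $(v^j_i)$ be a descent array for $h$ over this half.

We claim that $v_i^j\in K$ whenever $0\le j\le24$ and $j\le i\le72-2j$. Fix $h'\in\mathcal H$ and put $C=\{h'\le0\}$. We show by induction on $j$ that these vertices lie in $C$. This is clear for $j=0$; suppose it holds for some $j<24$. The convex set $C'=C\cap\{h\le-j-1\}$ is nonempty. By \eqref{descend} and Lemma \ref{proj}(c), the vertices $v^j_i$ and $v^j_{i+1}$ have a common neighbor $y_i\in C'$ for $j\le i\le71-2j$. The $y_i$ are consecutive vertices in a row of another descent array, so $d(y_{i-1},y_{i+1})=2$ by Lemma \ref{straight}(b). On the other hand $y_{i-1}\simeq v_i^{j+1}\simeq y_{i+1}$. Hence $v^{j+1}_i\in C$ for $j+1\le i\le70-2j$, proving the claim.

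In particular $p=v^0_{36}$, $y=v^{12}_{30}$ and $q=v^{24}_{24}$ belong to $K$, and $y\in I(p,q)$. The vertices $v^6_{30}$ and $v^6_{36}$ lie in one slice of $I(p,y)$. The vertices $v^{18}_{24}$ and $v^{18}_{30}$ lie in one slice of $I(y,q)$. Since rows are geodesics, both intervals have width at least $6$. By Lemma \ref{straight}(b), neither $(p,y)$ nor $(y,q)$ is straight for any height function. Lemma \ref{straight}(a) now shows that $h'(y)\le-1$ for all $h'\in\mathcal H$.
\end{proof}

For the rest of this section and in the next one, $G$ is a group generated by a finite set $S=S^{-1}$, and $|g|$ is the word length. Adding the identity to $S$ does not affect the condition $\ell(S)=0$, so we assume that $1\in S$. If $\ell(S)=0$, then for every vertex $x$ and every $\lambda>0$ the quantity $d(x,gx)-\lambda|g|$ tends to $-\infty$ with $|g|$. Maximizing it is the metric analogue of the Rota--Strang construction of almost extremal norms \cite{RS}.

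\begin{proposition}[An invariant height function]\label{invariant}
Let $G$ act on $\X$ with unbounded orbits and with $\ell(S)=0$. Then some ultrapower of an ultrapower of $\X$ carries a $G$--invariant saturated height function.
\end{proposition}

\begin{proof}
For $m\ge1$ let $g_m$ maximize $d(x,gx)-|g|/m$, and let $M_m$ be the maximum. Since the orbit is unbounded, $M_m\to\infty$. Put $u_m=g_mx$ and $r_m=d(x,u_m)=M_m+|g_m|/m$. For $a,b\in G$, comparison of $g_m$ with $ag_m$ and with $g_m^{-1}a^{-1}bg_m$ gives
$$d(x,au_m)\le r_m+\frac{|a|}m,\qquad d(au_m,bu_m)\le2r_m-M_m+\frac{|a|+|b|}m.$$
Also $d(x,au_m)\ge r_m-d(x,ax)$. Hence $(au_m|bu_m)_x\to\infty$.

Let $h$ be the height function on $\X^*$ given by Lemma \ref{limit} for $C_m=\{u_m\}$, and put $h_a(y)=h(a^{-1}y)$. Then $h(x)=0$, and $h_a(x)\le0$ for all $a\in G$. Fix $j\ge 0$. For large $m$ apply Lemma \ref{three}(d) to $x,au_m,bu_m$ with $r=2j$, and let $z_m$ be within distance $j$ of both resulting vertices. Then $z=(z_m)$ is a vertex of $\X^*$ with $h_a(z)\le-j$ and $h_b(z)\le-j$.

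The sets $K_j=\bigcap_{a\in G}\{h_a\le-j\}$ are convex and $G$--invariant, and $x\in K_0$. If $K_j$ is nonempty, then it contains an orbit, so it is unbounded. Proposition \ref{shrink}, applied to the functions $h_a+j$, shows that $K_{j+1}$ is nonempty. Thus all $K_j$ are nonempty, and $d(x,K_j)\ge j$. Apply Lemma \ref{limit} to $\X^*$ and the sets $K_j$. The resulting function is $G$--invariant because the sets $K_j$ are.
\end{proof}

\section{Groups preserving a height function}\label{sec:zero}

Until the final theorem of this section we assume that $G$ acts on $\X$ with $\ell(S)=0$ and preserves a saturated height function $h$. In particular, no element of $G$ is hyperbolic. Our aim is to find a bounded orbit.

For a straight pair $(a,v)$ with $a\ne v$, define the \emph{trace} of $a$ at $v$ by
$$T_v(a)=\pi(v)\cap\pi(c),\qquad\text{where }c\in D_a(v).$$
It is a nonempty subset of $\pi(v)$.

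\begin{lemma}[Traces]\label{trace}
Let $(a,v)$ and $(v,b)$ be straight pairs with $a,b\ne v$.
\begin{itemize}
\item[(a)] The set $T_v(a)$ does not depend on the choice of $c$.
\item[(b)] If $T_v(a)\cap T_v(b)=\emptyset$, then $v\in I(a,b)$, the pair $(a,b)$ is straight, and $T_b(a)=T_b(v)$.
\item[(c)] If $(a,b)$ is straight, then $T_v(a)$ and $T_v(b)$ are nested or disjoint.
\item[(d)] Let $y\in T_v(a)$. Then $d(y,y')\le d(v,a)$ for all $y'\in\pi(a)$. If $y'\in T_a(v)$ and $d(v,a)\ge2$, then $d(y,y')\le d(v,a)-1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $c,c'\in D_a(v)$ be distinct. Let $e$ be a common neighbor of $c,c'$ closer to $a$, and let $y'\in\pi(\{c,c',e\})$. Straightness gives $y'\not\sim v$. If $y\in\pi(v)\cap\pi(c)$, then $y\sim y'$. The $4$--cycle $y,v,c',y'$ is not induced, so $y\sim c'$.

(b), (c) Suppose the two traces are not nested. By (a) and Lemma \ref{proj}(b), no vertex of $D_a(v)$ is equal or adjacent to a vertex of $D_b(v)$. So $v\in I(a,b)$ by Lemma \ref{three}(c). We show that $(a,b)$ is then straight if and only if the traces are disjoint.

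A common vertex of the traces lies in $I(a,b)$ and below $v$. Conversely, suppose $(a,b)$ is not straight. By Lemma \ref{straight}(c), the slice of $I(a,b)$ containing $v$ has a vertex below $v$. By \eqref{descend} and convexity, this slice contains some $y\in\pi(v)$. By the triangle condition, $y$ has a neighbor in $D_a(v)$ and a neighbor in $D_b(v)$. Thus $y$ lies in both traces.

The last assertion of (b) follows from (a), since $D_v(b)\subseteq D_a(b)$.

(d) By (a), $y$ can be taken as the first vertex of row $1$ of a descent array over any geodesic from $v$ to $a$. This row has length $d(v,a)-1$ and ends in the clique $\pi(a)$. In the second situation it can be chosen to end at $y'$.
\end{proof}

Let $v_0,v_1,\dots$ be a sequence in which consecutive vertices are distinct and form straight pairs. Induction using Lemma \ref{trace}(b) gives
\begin{equation}\label{chain}
T_{v_i}(v_{i-1})\cap T_{v_i}(v_{i+1})=\emptyset\ \text{ for }0<i<n
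\quad\Longrightarrow\quad d(v_0,v_n)=\sum_{i<n}d(v_i,v_{i+1}).
\end{equation}

\begin{lemma}[A vertex of small displacement]\label{small}
There is a vertex $x$ such that $S^2x$ is a clique.
\end{lemma}

\begin{proof}
For a vertex $x$ and $g\in G$ put
$$\rho_x(g)=\max\{1,d(x,gx)\},\qquad\val_x(g)=\rho_x(g)-|g|/5,\qquad M(x)=\max_{g\in G}\val_x(g).$$
The numbers $M(x)$ are multiples of $1/5$ and are at least $1$. So they have a minimum $M$. If $M(x)=1$, then $d(x,gx)\le1$ for $|g|\le4$, and the lemma follows. Suppose that $M>1$.

\medskip\noindent
{\bf Claim 1:} {\it For every vertex $x$ there is a vertex $x'$ such that $\rho_{x'}(g)\le\rho_x(g)$ for all $g\in G$, with strict inequality whenever $(x,gx)$ is not straight.}

\medskip\noindent
{\bf Proof of Claim 1:} By Lemma \ref{straight}(b),(c), for each $g$ we can choose $y_g\in\pi(x)$ and $y_g'\in\pi(gx)$ with $d(y_g,y_g')\le\rho_x(g)-1$, and with strict inequality if $(x,gx)$ is not straight. The vertices $y_g$ and $g^{-1}y_g'$, $g\in G$, form a countable clique in $\pi(x)$. Let $x'$ be a common lower neighbor of this clique. Then $x'\in\pi(y_g)$ and $gx'\in\pi(y_g')$. So $d(x',gx')\le d(y_g,y_g')+1$ by Lemma \ref{straight}(c), proving the claim.

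\medskip
Start at a vertex $x_0$ with $M(x_0)=M$, and let $F$ be the finite symmetric set of all $g$ with $\val_{x_0}(g)\ge M-1$. The sum of $\rho_x(g)$ over $g\in F\cup F^2$ cannot decrease forever. Hence, repeating Claim 1, we reach a vertex $x$ with $M(x)=M$ such that $(x,gx)$ is straight for all $g\in F\cup F^2$, and such that
$$E=\{g\in G:\ \val_x(g)\ge M-1,\ gx\ne x\}\subseteq F.$$
For $g\in E$ write $T_g=T_x(gx)$ and $T_g^+=T_g\cup T_{g^{-1}}$. Note that $T_{gx}(x)=gT_{g^{-1}}$. By Lemma \ref{trace}(c), the sets $T_g$ are pairwise nested or disjoint. Call $g$ \emph{extremal} if $\val_x(g)=M$. Then $d(x,gx)\ge2$, $g\in E$, and $g^{-1}$ is extremal too.

\medskip\noindent
{\bf Claim 2:} {\it Some vertex $y$ lies in $T^+_g$ for all $g\in E$, and in $T_g$ for all extremal $g$.}

\medskip\noindent
{\bf Proof of Claim 2:} Let $g,g'\in E$. If both $T_{g^{-1}}\cap T_{g'}$ and $T_{g'^{-1}}\cap T_g$ were empty, then \eqref{chain}, applied to $x,gx,gg'x,gg'gx,\dots$, would show that $gg'$ is hyperbolic. Hence $T^+_g$ meets $T^+_{g'}$. Taking $g'=g$, we see that $T_g$ meets $T_{g^{-1}}$, so $T^+_g$ is one of these two sets.

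If $g,g'$ are extremal and $T_g\cap T_{g'}=\emptyset$, then \eqref{chain} for $gx,x,g'x$ gives $\val_x(g^{-1}g')\ge2M$. If $g$ is extremal, $g'\in E$ and $T_g\cap T^+_{g'}=\emptyset$, then \eqref{chain} for $gx,x,g'x,g'gx$ gives $\val_x(g^{-1}g'g)\ge2M+\val_x(g')$. Both values exceed $M$, which is impossible. Thus the finitely many sets in the claim pairwise intersect. They are therefore nested, and have a common vertex.

\medskip
We show that $\val_y(g)<M$ for every $g\in G$. If $gx=x$, then $y,gy\in\pi(x)$, so $\rho_y(g)=1$. If $\val_x(g)<M-1$, we use the bound $\rho_y(g)\le\rho_x(g)+1$ of Lemma \ref{straight}(c). If $g\in E$ is not extremal, then $y\in T_x(gx)$ or $gy\in T_{gx}(x)$, so $\rho_y(g)\le\rho_x(g)$ by Lemma \ref{trace}(d). If $g$ is extremal, then both memberships hold, and $\rho_y(g)\le\rho_x(g)-1$. Hence $M(y)<M$, a contradiction.
\end{proof}

Call a nonempty countable clique $\sigma$ in one level \emph{coherent} if $\sigma$ and $s\sigma$ are nested for each $s\in S$. Let $\Pi(\sigma)$ be the set of vertices two levels below $\sigma$ which are at distance $2$ from all vertices of $\sigma$. By saturation,
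\begin{equation}\label{shadow}
\Pi(\sigma)=\bigcup_{y\in\pi(\sigma)}\pi(y)\neq\emptyset.
\end{equation}
The set $\Pi(\sigma)$ has diameter at most $4$, and both $\pi$ and $\Pi$ reverse inclusions. Call $\sigma$ \emph{folded} if $\Pi(\sigma)$ and $a\Pi(\sigma)$ are nested for every $a\in G$ such that $\sigma\cup a\sigma$ is a clique.

\begin{lemma}[Existence of a folded clique]\label{exists}
There is a folded coherent clique.
\end{lemma}

\begin{proof}
Let $x$ be as in Lemma \ref{small} and let $y\in\pi(Sx)$. For $s\in S$, both $Sx$ and $sSx$ contain $x$ and lie in the clique $S^2x$. By Lemma \ref{proj}(b), $\pi(Sx)$ and $\pi(sSx)$ are nested. Hence $\sigma=\pi(Sx)\cap Gy$ is coherent.

Suppose $\sigma$ is not folded. Then there are $a\in G$, $z\in\Pi(a\sigma)\setminus\Pi(\sigma)$ and $z'\in\Pi(\sigma)\setminus\Pi(a\sigma)$, with $\sigma\cup a\sigma$ a clique. Choose $u\in\sigma$ and $u'\in a\sigma$ with $d(u,z)>2$ and $d(u',z')>2$. Choose $p\in\pi(a\sigma)$ adjacent to $z$, and $q\in\pi(\sigma)$ adjacent to $z'$. Then $p\not\sim u$ and $q\not\sim u'$, so $u\in I(u',q)$. We claim that
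\begin{equation}\label{apart}
\pi(p)\cap\pi(q)=\emptyset.
\end{equation}
Indeed, a common vertex of these sets is equal or adjacent to $z$. It would give $u',q\in B_2(z)$, and hence $u\in B_2(z)$, which is false.

Let $c\in\pi(\sigma\cup a\sigma)$ and put $\sigma'=\pi(\sigma)\cap G\{p,q,c\}$. This clique is coherent, and $q,c\in\sigma'$, while $p,c\in a\sigma'$. We show that it is folded. Otherwise, by \eqref{shadow}, there is $b\in G$ such that $A=\sigma'\cup b\sigma'$ is a clique and $\pi(\sigma')$, $\pi(b\sigma')$ are not nested. Choose $y_1\in\pi(\sigma')\setminus\pi(b\sigma')$ and $y_2\in\pi(b\sigma')\setminus\pi(\sigma')$. The sets $N(y_1)\cap A$ and $N(y_2)\cap A$ are not nested. By Lemma \ref{proj}(b) they are disjoint, so they are equal to $\sigma'$ and $b\sigma'$. By the same lemma, a lower vertex with neighbors in both $\sigma'$ and $b\sigma'$ is adjacent to all of $A$.

Put $g=ba^{-1}$. Then $c\in\sigma'$ and $gc\in b\sigma'$ are adjacent, and $\pi(c)\cap\pi(gc)\subseteq\pi(\sigma')\cap\pi(b\sigma')$. Consequently
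$$T_c(gc)\subseteq\pi(\sigma')\subseteq\pi(q),\qquad T_c(g^{-1}c)\subseteq g^{-1}\pi(b\sigma')=\pi(a\sigma')\subseteq\pi(p).$$
By \eqref{apart} and \eqref{chain}, $d(c,g^nc)=n$ for all $n\ge0$. So $g$ is hyperbolic, a contradiction.
\end{proof}

\begin{lemma}[Folded cliques bound orbits]\label{bounded}
If $\sigma$ is a folded coherent clique, then $G$ has an orbit of diameter at most $4$.
\end{lemma}

\begin{proof}
Write $\Pi=\Pi(\sigma)$. If $\Pi$ is $G$--invariant, we are done. Otherwise coherence gives $t\in S$ with $t\sigma\subseteq\sigma$ and $t\Pi\supsetneq\Pi$. The cliques $t^m\sigma$ decrease with $m$, and the sets $t^m\Pi$ strictly increase. The union $Z=\bigcup_{m\ge0}t^m\Pi$ has diameter at most $4$.

Join $g,g'\in G$ by an edge if $gt^m\sigma\cup g't^m\sigma$ is a clique for some $m\ge0$. By coherence $g$ is joined to $gs$ for $s\in S$, so this graph on $G$ is connected. If $g,g'$ are joined, then $gt^m\Pi$ and $g't^{m'}\Pi$ are nested for all large $m,m'$, because $\sigma$ is folded. It follows that $gZ$ and $g'Z$ are nested.

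Let $g_0,\dots,g_r$ be a shortest path in this graph, and put $Z_k=g_kZ$. We claim that there is no $0<k<r$ with $Z_k\subseteq Z_{k-1}\cap Z_{k+1}$. Suppose there is one. Choose $m_0$ which witnesses both edges at $g_k$, and choose $z\in Z_k\setminus g_kt^{m_0}\Pi$. There is $v\in g_kt^{m_0}\sigma$ with $d(v,z)>2$. For some $m\ge m_0$, the vertex $z$ lies in both $g_{k-1}t^m\Pi$ and $g_{k+1}t^m\Pi$. Since $g_{k-1}$ and $g_{k+1}$ are not joined, there are distinct nonadjacent vertices $v_-\in g_{k-1}t^m\sigma$ and $v_+\in g_{k+1}t^m\sigma$. They lie in $B_2(z)$ and are both adjacent to $v$. This contradicts the convexity of $B_2(z)$.

Thus the sequence $Z_0,\dots,Z_r$ first increases and then decreases, and some $Z_k$ contains both $Z_0$ and $Z_r$. Hence $d(g_0z,g_rz)\le4$ for $z\in Z$. As $g_0$ and $g_r$ are arbitrary, the lemma follows.
\end{proof}

We now drop the standing assumptions and prove Theorems B and C.

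\begin{theorem}[Ellipticity]\label{elliptic}
Let $G$ be generated by a finite symmetric set $S$ and act on a weakly systolic complex. The following conditions are equivalent:
\begin{itemize}
\item[(i)] the orbits of $G$ are bounded;
\item[(ii)] no element of $G$ is hyperbolic;
\item[(iii)] $\ell(S)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
The implication (i)$\Rightarrow$(ii) is clear, and (ii)$\Rightarrow$(iii) follows from Theorem \ref{bw}. Suppose (iii) holds and the orbits are unbounded. By Proposition \ref{invariant}, after passing twice to an ultrapower, $G$ preserves a saturated height function. The orbits are still unbounded and $\ell(S)$ is still $0$. This contradicts Lemmas \ref{exists} and \ref{bounded}.
\end{proof}

\section{Fixed point theorem}\label{sec:fix}

To prove Theorem D we must find an invariant simplex for a group with bounded orbits. For infinite bridged graphs, invariant simplex theorems go back to Polat \cite{Po}, who also relies on compactness. We begin with a bound on the radius. For bridged graphs it follows from an inequality of Farber \cite{Fa}.

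\begin{lemma}[Radius]\label{radius}
If $\X$ has finite diameter $n\ge3$, then every finite set of vertices lies in a ball of radius $n-1$.
\end{lemma}

\begin{proof}
Otherwise there is a minimal family of balls $C_i=B_{n-1}(u_i)$, $1\le i\le k$, with empty intersection. Any two of these balls intersect, so $k\ge3$. Choose $w_1\in\bigcap_{i\ne1}C_i$; it is at distance $1$ from $C_1$. For $j\ne1$, apply Lemma \ref{proj}(a) to $C_1$, $w_1$ and a vertex of $\bigcap_{i\ne j}C_i$. This gives a neighbor $w_j$ of $w_1$ in $\bigcap_{i\ne j}C_i$. The vertices $w_1,\dots,w_k$ form a clique, with $d(u_i,w_i)=n$ and $d(u_i,w_j)=n-1$ for $i\ne j$. A neighbor of $w_j$ in $C_j$ is equal or adjacent to $w_i$. Therefore
\begin{equation}\label{none}
N(w_j)\cap C_j\cap B_{n-2}(u_i)=\emptyset\qquad(i\ne j).
\end{equation}

\noindent
{\it Case 1: $n=3$.} Since $w_3\notin I(u_1,u_2)$, Lemma \ref{three}(c) gives $z\in D_{u_1}(w_3)\cap C_2$. By \eqref{none}, $z\not\sim w_2$. In the same way there is $z'\in D_{u_1}(w_2)$ with $z'\not\sim w_3$. Since there is no induced $4$--cycle, $z$ and $z'$ are distinct and nonadjacent. Thus $u_1\in I(z,z')\subseteq B_2(w_1)$, a contradiction.

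\medskip\noindent
{\it Case 2: $n\ge4$.} By the triangle condition, whenever $r\geq1$ and $v\simeq v'$ lie in $B_r(u_1)$, some vertex of $B_{r-1}(u_1)$ is equal or adjacent to both. Choose $u_2=v_0\simeq v_1\simeq\dots\simeq v_n=u_3$. There are $a,b\in C_1$ with $a\simeq v_1,v_2$ and $b\simeq v_2,v_3$. If $v_2\in C_1$ we take $a=b=v_2$, and otherwise $a\simeq b$ by convexity. So there is $z\in B_{n-2}(u_1)$ with $z\simeq a,b$. Then $d(z,u_2)\le3\le n-1$ and $d(z,u_3)\le n-1$. Hence $z\in C_1\cap C_2\cap C_3$, and $k\ge4$.

By Lemma \ref{proj}(a), $w_4$ has a neighbor $y\in B_{n-2}(u_1)\cap I(w_4,z)$, and $y\in C_2\cap C_3$ by convexity. Let $y'\in B_{n-2}(u_1)$ be a common neighbor of $w_2,w_3,w_4$. By \eqref{none} we have $y'\notin C_3$. So $y\ne y'$, and $y\sim y'$ since both lie in $D_{u_1}(w_4)$. Now $y$ and $w_2$ are distinct neighbors of $y'$ in $C_3$. Thus $y\sim w_2$, contrary to \eqref{none}.
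\end{proof}

\begin{theorem}[Bounded orbits]\label{fix}
Let a group $G$ act with bounded orbits on a weakly systolic complex $\X$ without infinite cliques. Then $G$ stabilizes a simplex.
\end{theorem}

\begin{proof}
Since balls are convex, the convex hull of an orbit is bounded. Replace $\X$ by a nonempty $G$--invariant convex set of least diameter $n$. The cliques $D_u(v)$ are finite, so all intervals are finite. It follows that $\X$ is convex in each of its ultrapowers. Let $\U$ be an ultrafilter on the set of finite sets of vertices such that every vertex lies in $\U$--almost all of them.

Suppose $n\ge3$. By Lemma \ref{radius}, the ultrapower along $\U$ contains a vertex $w$ within distance $n-1$ of all vertices of $\X$. Let $c$ be a vertex of $\X$ nearest to $w$. For $u\in\X$, Lemma \ref{proj}(a) gives a nearest vertex $c'\in I(w,u)$ with $d(c,c')\le d(w,c')$. Hence $d(c,u)\le d(w,u)\le n-1$. So $\bigcap_{u\in\X}B_{n-1}(u)$ is a nonempty invariant convex subset of $\X$ of diameter less than $n$, a contradiction.

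If $n\le1$, then $\X$ is a simplex. If $\X$ is finite, the result is \cite[Theorem C]{CO}, applied to the image of $G$ in the automorphism group of $\X$. It remains to treat an infinite $\X$ of diameter $2$. We reduce this case to the finite one.

\medskip\noindent
{\bf Claim 1:} {\it In any ultrapower $\X^*$, two vertices at distance $2$ have a common neighbor in $\X$.}

\medskip\noindent
{\bf Proof of Claim 1:} Suppose a vertex $a\notin\X$ of some ultrapower has a neighbor in $\X$. Its neighbors in $\X$ form a finite clique $\kappa_a$. By Lemma \ref{proj}(a), every vertex of $\X$ is within distance $1$ of $\kappa_a$. Since $\kappa_a$ is finite, the same is true for every vertex of every ultrapower. At least one such $a$ exists, because $\X$ has a vertex of infinite degree. It follows that every vertex $a\in\X^*\setminus\X$ has a neighbor in $\X$.

Now let $d(a,b)=2$ in $\X^*$. If $a,b\in\X$, the claim is clear. If, say, $a\notin\X$, then $b$ has a neighbor in $\kappa_a$. This proves the claim.

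\medskip
Call $(u,v,w)$ a \emph{test} if $v\simeq w$ and $d(u,v)=d(u,w)=2$. A \emph{net} is a finite set of vertices of $\X$ containing a common neighbor of $u,v,w$ for every test $(u,v,w)$ in $\X$.

\medskip\noindent
{\bf Claim 2:} {\it Nets exist, and there are finitely many nets of least cardinality.}

\medskip\noindent
{\bf Proof of Claim 2:} If there is no net, choose for each finite set a test with no common neighbor in this set. In the ultrapower along $\U$ we obtain a test $(u,v,w)$ with no common neighbor in $\X$. But by Claim 1 each of $v,w$ has a neighbor in the convex set $\X\cap B_1(u)$. Lemma \ref{proj}(c) gives a contradiction.

Suppose there is an infinite sequence of distinct nets of least cardinality $k$. Regard them as $k$--tuples and pass to the limit along a nonprincipal ultrafilter on $\mathbb N$. We get a $k$--tuple in the ultrapower, not contained in $\X$, which contains a common neighbor for every test in $\X$. These common neighbors lie in $\X$, by convexity. So there is a smaller net, a contradiction.

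\medskip
Let $\mathbf Y$ be the subgraph induced by the union of all nets of least cardinality. It is finite, nonempty and $G$--invariant. Since it contains a net, it has diameter at most $2$ and satisfies the triangle condition. It has no induced $4$--cycle, so it is weakly bridged. By \cite[Theorem C]{CO}, $G$ stabilizes a simplex of $\mathbf Y$.
\end{proof}

Theorem D follows. The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are trivial, and (c)$\Rightarrow$(a) is the combination of Theorems \ref{elliptic} and \ref{fix}. A torsion group satisfies (c), and it fixes the barycenter of an invariant simplex.

\begin{corollary}[Torsion subgroups]\label{torsion}
Let $G$ act on a weakly systolic complex without infinite cliques, with all simplex stabilizers of order at most $N$. Then every torsion subgroup of $G$ has order at most $N$. In particular, torsion subgroups of weakly systolic groups are finite.
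\end{corollary}

\begin{proof}
Any $N+1$ distinct elements of a torsion subgroup would generate a group which stabilizes a simplex, by Theorem D. This is impossible. For a geometric action the complex is locally finite and the simplex stabilizers have bounded order.
\end{proof}

\section{Remarks on the hypotheses}\label{sec:final}

\begin{remark}
Finite generation cannot be omitted from Theorems C and D. A countable group which is not finitely generated acts on a tree so that each element fixes a vertex but the orbits are unbounded \cite[Chapter I, Theorem 15]{Se}.
\end{remark}

\begin{remark}
Infinite cliques must be excluded in Theorem D. An infinite finitely generated torsion group acts on the complete graph on its own elements, and it stabilizes no simplex. In Theorem C one cannot even replace bounded orbits by an invariant, possibly infinite, clique. For example, let $\mathbb Z$ act on the intersection graph of its finite intervals. This graph is chordal, hence weakly bridged, and has diameter $2$, but no orbit is a clique.

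We do not decide whether a \emph{finite} group must stabilize a simplex of a weakly systolic complex which has infinite cliques. For systolic complexes see \cite[Section 7]{CO}.
\end{remark}

\begin{remark}
Theorem C depends on the combinatorial structure of the complex and not only on its coarse geometry. As noted in \cite{HO}, every infinite finitely generated group acts with unbounded orbits on a locally finite Gromov hyperbolic graph, namely the combinatorial horoball over its Cayley graph. This action has no hyperbolic elements. By Theorem C, such a horoball is never equivariantly quasi-isometric to a weakly bridged graph.
\end{remark}

\begin{thebibliography}{HIJKW}

\bibitem[BW]{BW} M. A. Berger and Y. Wang, \emph{Bounded semigroups of matrices}, Linear Algebra Appl. 166 (1992), 21--27.

\bibitem[BF]{BF} E. Breuillard and K. Fujiwara, \emph{On the joint spectral radius for isometries of non-positively curved spaces and uniform growth}, Ann. Inst. Fourier 71 (2021), 317--391.

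\bibitem[CCHO]{CCHO} J. Chalopin, V. Chepoi, H. Hirai and D. Osajda, \emph{Weakly modular graphs and nonpositive curvature}, Mem. Amer. Math. Soc. 268 (2020), no. 1309.

\bibitem[Ch89]{Ch89} V. Chepoi, \emph{Classification of graphs by means of metric triangles}, Metody Diskret. Analiz. 49 (1989), 75--93.

\bibitem[Ch00]{Ch00} V. Chepoi, \emph{Graphs of some CAT(0) complexes}, Adv. in Appl. Math. 24 (2000), 125--179.

\bibitem[CO]{CO} V. Chepoi and D. Osajda, \emph{Dismantlability of weakly systolic complexes and applications}, Trans. Amer. Math. Soc. 367 (2015), 1247--1272; arXiv:0910.5444.

\bibitem[DG]{DG} K. Duda and H. Gui, \emph{Local-to-global fixed point properties for graphical C(4)--T(4) and C(6) small cancellation complexes}, arXiv:2607.11360.

\bibitem[El]{El} T. Elsner, \emph{Isometries of systolic spaces}, Fund. Math. 204 (2009), 39--55.

\bibitem[Fa]{Fa} M. Farber, \emph{On diameters and radii of bridged graphs}, Discrete Math. 73 (1989), 249--260.

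\bibitem[HO]{HO} T. Haettel and D. Osajda, \emph{Locally elliptic actions, torsion groups, and nonpositively curved spaces}, arXiv:2110.12431.

\bibitem[Ha]{Ha} F. Haglund, \emph{Complexes simpliciaux hyperboliques de grande dimension}, preprint, Orsay, 2003.

\bibitem[HIJKW]{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem[J\'S]{JS} T. Januszkiewicz and J. \'Swi\c atkowski, \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

\bibitem[La]{La} I.-C. Laz\u ar, \emph{Minimal displacement set for weakly systolic complexes}, arXiv:2409.03850.

\bibitem[NOP]{NOP} S. Norin, D. Osajda and P. Przytycki, \emph{Torsion groups do not act on $2$-dimensional CAT(0) complexes}, Duke Math. J. 171 (2022); arXiv:1902.02457.

\bibitem[OR]{OR} E. Oreg\'on-Reyes, \emph{Properties of sets of isometries of Gromov hyperbolic spaces}, Groups Geom. Dyn. 12 (2018), 889--910.

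\bibitem[Os]{Os} D. Osajda, \emph{A combinatorial non-positive curvature I: weak systolicity}, arXiv:1305.4661.

\bibitem[Pl]{Pl} V. A. Pliss, \emph{On a conjecture of Smale}, Differ. Uravn. 8 (1972), 268--282.

\bibitem[Po]{Po} N. Polat, \emph{On infinite bridged graphs and strongly dismantlable graphs}, Discrete Math. 211 (2000), 153--166.

\bibitem[Pr]{Pr} P. Przytycki, \emph{The fixed point theorem for simplicial nonpositive curvature}, Math. Proc. Cambridge Philos. Soc. 144 (2008), 683--695.

\bibitem[RS]{RS} G.-C. Rota and G. Strang, \emph{A note on the joint spectral radius}, Indag. Math. 22 (1960), 379--381.

\bibitem[Se]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
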